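# Uniqueness for the Inverse Medium Problem with One Plane Wave and a Contrast of Fixed Sign near the Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a two-dimensional index of refraction from the far field of a single incident plane wave, measured on an arc of directions and a band of frequencies. We prove that a bounded measurable index is determined, among all bounded measurable indices, when its contrast has one sign (and a standard profile) in a neighborhood of the outer boundary of its support. Inside this layer the contrast may be large, discontinuous and of arbitrary sign, and no condition is placed on the rays. The proof combines a resolvent estimate for the interior transmission problem, a low frequency analysis in an indefinite inner product space, and Luecking's theorem on Toeplitz operators of finite rank.

**Résumé.** Nous étudions l'identification d'un indice de réfraction bidimensionnel à partir du champ lointain d'une seule onde plane, mesuré sur un arc de directions et une bande de fréquences. Nous montrons qu'un indice mesurable borné est déterminé de manière unique lorsque son contraste a un signe fixe (et un profil standard) au voisinage du bord extérieur de son support. Aucune hypothèse de signe, de régularité ou de petitesse n'est faite à l'intérieur.

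## 1. Introduction

The fixed angle inverse scattering problem asks whether a penetrable medium can be identified from one illumination. We consider a medium in the plane, for which the direct problem is

$$
\Delta u+k^2nu=0\ \text{ in }\mathbb R^2,\qquad u=u^i+u^s,\qquad u^i=e^{ik\theta\cdot x},\qquad \lim_{|x|\to\infty}|x|^{1/2}\big(\partial_{|x|}u^s-iku^s\big)=0. \tag{1}
$$

Here $k>0$ is the wave number and $\theta\in S^1$ is fixed. By an *index of refraction* we mean a real function $n\in L^\infty(\mathbb R^2)$, bounded below by a positive constant, whose contrast $m:=n-1$ has compact support. The sound speed is $n^{-1/2}$. Problem (1) is uniquely solvable for every $k>0$ (see [2, Chapter 1]), and the far field pattern of $u^s$ is

$$
u^\infty(\omega,k)=\frac{e^{i\pi/4}k^2}{\sqrt{8\pi k}}\int e^{-ik\omega\cdot y}\,m(y)u(y)\,dy,\qquad \omega\in S^1. \tag{2}
$$

The question is whether $u^\infty$ determines $n$. The data and the unknown both depend on two variables. Several frequencies are needed, since one plane wave at one frequency does not determine even a homogeneous medium [24].

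For a potential, in place of an index of refraction, generic uniqueness was proved by Stefanov [21]. Rakesh and Salo [17] proved uniqueness from two opposite plane waves by adapting the Carleman method of Bukhgeim and Klibanov [1].

Less is known for the sound speed, because the rays then depend on the unknown. Oksanen, Rakesh and Salo [15] describe this case as a longstanding open problem, and show that one plane wave distinguishes a constant speed from any other smooth speed. One plane wave also determines smooth speeds that are close to a constant [14, 19]. Large smooth speeds are recovered in [16] from finitely many plane waves and complementary solutions, under pseudoconvexity, no-caustics and spanning conditions. Related three-dimensional problems are treated by Carleman estimates in [9, 10]. Other single measurement results use a nonzero initial state [22] or a specially designed source [4]. To our knowledge, no published theorem covers large, discontinuous or trapping media illuminated by one plane wave.

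We prove uniqueness for such media under a condition that concerns only a boundary layer. A sign condition of this type is familiar from the theory of transmission eigenvalues, where Sylvester [23] showed that it implies discreteness; see also [8, 18], and [5, 20] for contrasts vanishing on the boundary. We need all positive frequencies, or equivalently a band of them, whereas the time domain results above use a finite observation time.

The article is organized as follows.

In Section 2 we separate the term $\log k$ from the fundamental solution and relate the data to the resolvent of a compact operator $X(k)$. This is the same logarithm that relates the sheets of the scattering matrix in even dimensions (see [3]). Letting $k\to0$ then gives orthogonality relations with harmonic functions, a device used for other problems in [11, 12].

In Section 3 we study the interior transmission problem, following the approach of [8, 23]. Its resolvent has a pole of finite order at $k=0$, and this limits the order to which a wave can be invisible at low frequency.

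In Section 4 we use this bound to invert $I-sX(k)$ when $s$ is a large negative power of $k$. The difficulty is that the form $\int m\,p\,h$ on harmonic polynomials is indefinite and may be degenerate.

In Section 5 we deduce that the Toeplitz operator whose symbol is the difference of the two contrasts has finite rank, and we conclude by Luecking's theorem [13]. Auxiliary facts are collected in the Appendix.

The following assumption will be made on one of the two media.

**Assumption 1.** There is a bounded open set $D$, with $\mathbb R^2\setminus\overline D$ connected, such that $m=0$ outside $D$. Moreover, there are a compact set $K\subset D$, a sign $\sigma\in\{1,-1\}$ and a constant $c>0$ such that

$$c\,a\le\sigma m\le c^{-1}a\qquad\text{a.e. in }D\setminus K,$$

where one of the following holds:

1. $D$ is Lipschitz and $a=1$.
2. $D$ is of class $C^2$, and $a=\rho^\gamma$ or $a=\exp(-\rho^{-\gamma})$ for some $\gamma>0$. Here $\rho\in C^2(\overline D)$ is positive in $D$, and $\rho=0$, $\nabla\rho\ne0$ on $\partial D$.

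The first case describes a jump across $\partial D$, and the second includes $C^\infty$ sound speeds. The layer $D\setminus K$ may be arbitrarily thin, and nothing is required of $m$ on $K$.

**Theorem 1.** *Let $n_1$ and $n_2$ be indices of refraction, and suppose that $n_1$ satisfies Assumption 1. If, for one incident direction $\theta$,*

$$u_1^\infty(\omega,k)=u_2^\infty(\omega,k)$$

*for all $\omega$ in a nonempty open arc and all $k$ in a nonempty open interval of $(0,\infty)$, then $n_1=n_2$ almost everywhere.*

No hypothesis is made on $n_2$. In particular, the set $D$ need not be known.

## 2. Formulation of the inverse problem

We choose coordinates so that $\theta=(1,0)$ and write $z=x_1+ix_2$. Let $B$ be an open disc centered at $0$ that contains $\overline D$ and the support of $m_2$. We use the *bilinear* pairing $(\varphi,\psi)=\int_B\varphi\psi\,dx$, and the analogous pairing on $\ell^2$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $k\downarrow0$.

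### 2.1. Harmonic polynomials and Bessel functions

Let $\mathcal H$ be the space of real harmonic polynomials, and let $\mathcal H_l$ consist of those of degree less than $l$. We write $\mathcal H^{\mathbb C}$ and $\mathcal H_l^{\mathbb C}$ for the complexifications. Let $(h_\alpha)$ be the basis formed by $1$, $\sqrt2\,\mathrm{Re}\,z^l$ and $\sqrt2\,\mathrm{Im}\,z^l$ for $l\ge1$, and let $|\alpha|$ be the degree of $h_\alpha$.

Put $\kappa_l=(2^l\,l!)^{-1}$ and write the Bessel function as $J_l(t)=\kappa_lt^lj_l(t)$. Then $j_l$ is even and entire, $j_l(0)=1$, and $|j_l|\le1$ on $\mathbb R$. Define

$$e_\alpha(k,x)=h_\alpha(x)\,j_{|\alpha|}(k|x|),$$

and let $V_k:\mathcal H^{\mathbb C}\to L^2(B)$ be the linear map with $V_kh_\alpha=e_\alpha(k,\cdot)$.

The function $V_kh$ solves the Helmholtz equation, is entire in $k$, and equals $h$ at $k=0$. For real $k$ the $e_\alpha$ are real, nonzero and mutually orthogonal in $L^2(B)$, with $\|e_\alpha\|\le C^{|\alpha|+1}$. The addition theorem and the Jacobi–Anger formula read

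$$
J_0(k|x-y|)=\frac1{2\pi}\int_{S^1}e^{ik\omega\cdot(x-y)}d\omega=\sum_\alpha\kappa_{|\alpha|}^2k^{2|\alpha|}e_\alpha(k,x)e_\alpha(k,y), \tag{3}
$$

$$
u^i=\sum_{l\ge0}k^lV_kZ_l,\qquad Z_0=1,\quad Z_l=i^l\kappa_l\,(z^l+\bar z^l)\quad(l\ge1). \tag{4}
$$

### 2.2. Relating the far field to the resolvent of an operator

The outgoing fundamental solution splits as

$$\tfrac i4H^{(1)}_0(k|x|)=G_k(x)+\ell(k)J_0(k|x|),\qquad \ell(k)=\tfrac i4-\tfrac1{2\pi}\big(\log\tfrac k2+\gamma_E\big).$$

Here $\gamma_E$ is Euler's constant, and $G_k(x)$ is the sum of $-\frac1{2\pi}J_0(k|x|)\log|x|$ and an entire function of $k^2|x|^2$ with real coefficients.

Let $G(k)$ and $J(k)$ be the operators on $L^2(B)$ with kernels $G_k(x-y)$ and $J_0(k|x-y|)$. They are compact, symmetric, entire in $k$, and real for real $k$. Also $(\Delta+k^2)G(k)=-I$. For $|k|$ small and $j=1,2$, set

$$T_j(k)=m_j\big(I-k^2G(k)m_j\big)^{-1},\qquad X_j(k)=J(k)T_j(k).$$

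These operators are holomorphic in $k$, and $X_j(k)$ is compact. By the Neumann series, $T_j(k)$ is symmetric, real for real $k$, and $T_j(0)=m_j$.

The Lippmann–Schwinger equation is $u_j=u^i+k^2(G+\ell J)m_ju_j$. In terms of $v_j=(I-k^2Gm_j)u_j$ it becomes

$$
v_j=u^i+sX_j(k)v_j,\qquad s=k^2\ell(k),\qquad m_ju_j=T_jv_j. \tag{5}
$$

The next lemma shows that $s$ may be treated as a variable independent of $k$. Let $\mathcal K(k)$ be the linear span of the functions $(I-sX_1(k))^{-1}u^i$, where $s$ ranges over all complex numbers for which the inverse exists.

**Lemma 1.** *Under the hypotheses of Theorem 1, $X_1(k)=X_2(k)$ on $\mathcal K(k)$ for all sufficiently small $k>0$.*

*Proof.* The far field is real analytic on $S^1\times(0,\infty)$, so $u_1^\infty=u_2^\infty$ on this whole set. By (2) and (3), $Jm_1u_1=Jm_2u_2$. In view of (5), the function

$$F(k,s)=X_1(I-sX_1)^{-1}u^i-X_2(I-sX_2)^{-1}u^i=\sum_{p,q\ge0}F_{pq}k^ps^q,$$

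which is holomorphic near $(0,0)$ with values in $L^2(B)$, vanishes at $s=k^2\ell(k)$ for small $k>0$.

Suppose that $F\not\equiv0$. Let $N$ be the least integer for which the polynomial $P_N(t)=\sum_{p+2q=N}F_{pq}t^q$ is not zero. For each $\eta>0$ we have $k^2|\ell(k)|\le k^{2-2\eta}$ when $k$ is small. Hence the terms with $p+2q>N$ contribute $O(k^{(1-\eta)(N+1)})$, which is $o(k^N)$ if $\eta$ is small. It follows that $P_N(\ell(k))\to0$. This is impossible because $|\ell(k)|\to\infty$.

Thus $F\equiv0$, and $X_1^qu^i=X_2^qu^i$ for all $q\ge0$. Consequently $(X_1-X_2)X_1^qu^i=0$ for all $q$, so that $(X_1-X_2)(I-sX_1)^{-1}u^i=0$ for small $|s|$. Since $X_1$ is compact, the set of $s$ for which $I-sX_1$ is invertible is connected. The identity extends to this set by analyticity. $\square$

We now put $f=m_1-m_2$ and

$$\mathcal P=\{p\in\mathcal H^{\mathbb C}:\ (fp,h)=0\text{ for all }h\in\mathcal H^{\mathbb C}\}.$$

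**Lemma 2.** *Under the hypotheses of Theorem 1, suppose that $v(k)\in\mathcal K(k)$ converges in $L^2(B)$ to $p\in\mathcal H^{\mathbb C}$ along a sequence $k\downarrow0$. Then $p\in\mathcal P$. In particular $1\in\mathcal P$.*

*Proof.* Lemma 1 gives $J(T_1-T_2)v(k)=0$. By (3) and the orthogonality of the $e_\alpha$, we get $((T_1-T_2)v(k),e_\alpha)=0$ for every $\alpha$. In the limit, $(fp,h_\alpha)=0$. For the last assertion take $v(k)=u^i$, which corresponds to $s=0$. $\square$

It remains to produce enough elements of $\mathcal P$. This concerns the first medium only. In Sections 3 and 4 we therefore suppose that Assumption 1 holds and drop the subscript $1$.

## 3. Estimates for the interior transmission problem

The object of this section is the family of symmetric bilinear forms

$$b_k(p,h)=\big(T(k)V_kp,\,V_kh\big),\qquad b(p,h):=b_0(p,h)=\int_Dm\,p\,h\,dx,\qquad p,h\in\mathcal H.$$

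It is holomorphic near $k=0$ and real for real $k$.

We prove two properties. Lemma 3 says that $\sigma b$ is positive apart from finitely many directions. Theorem 2 says that in the directions where $b$ degenerates, $b_k$ vanishes only to bounded order. Lemma 4 serves to prove Theorem 2. Section 4 uses only Lemma 3 and Theorem 2.

Let $\mathcal U=L^2(D,a\,dx)$. Its dual for the pairing $\int_D\varphi\psi\,dx$ is $\mathcal U'=L^2(D,a^{-1}dx)$. Since $a$ is bounded, $\mathcal U'\subset L^2(D)\subset\mathcal U$. Since $|m|\le Ca$, multiplication by $m$ maps $\mathcal U$ into $\mathcal U'$. Assumption 1 gives

$$
\sigma\int_Dm|\varphi|^2dx\ \ge\ c\|\varphi\|_{\mathcal U}^2-C\|\varphi\|^2_{L^2(K)},\qquad\varphi\in\mathcal U. \tag{6}
$$

We also use the Hilbert space

$$\mathcal W=\{w\in H^2_0(D):\Delta w\in\mathcal U'\},\qquad\|w\|_{\mathcal W}=\|\Delta w\|_{\mathcal U'}.$$

It is compactly embedded in $\mathcal U'$ by Lemma 6 in the Appendix.

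### 3.1. A first estimate

**Lemma 3.** *The subspaces of $\mathcal H$ on which $\sigma b(p,p)\le0$ have bounded dimension.*

*Proof.* The harmonic functions in $\mathcal U$ form a closed subspace. By interior estimates, restriction from this subspace to $L^2(K)$ is compact. So on a subspace of finite codimension, the last term in (6) is at most half of the preceding one. A subspace on which $\sigma b\le0$ meets it only in $0$. $\square$

### 3.2. A second estimate

For $\lambda\in\mathbb C$, define $A(\lambda):\mathcal U\times\mathcal W\to\mathcal U'\times\mathcal W'$ by

$$A(\lambda)(u,w)=\Big(mu+(\Delta+\lambda)w,\ \ y\mapsto\int_Du\,(\Delta+\lambda n)y\,dx\Big).$$

The equation $A(k^2)(u,w)=0$ is the interior transmission eigenvalue problem for the total field $u$ and the incident field $u-k^2w$.

**Lemma 4.** *There is an integer $\nu\ge0$ such that $A(k^2)$ is invertible for small $k>0$ and $\|A(k^2)^{-1}\|=O(k^{-\nu})$.*

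*Proof.* We proceed in two steps.

*Step 1: $A(\lambda)$ is Fredholm of index zero.* The operator $A(\lambda)-A(0)$ is compact, because the embedding $\mathcal W\subset\mathcal U'$ is compact. So we may take $\lambda=0$.

Let $\mathcal U_0$ be the set of $u\in\mathcal U$ with $\int u\Delta y=0$ for all $y\in\mathcal W$. Its elements are harmonic, and its orthogonal complement in $\mathcal U$ is $\mathcal U_1=a^{-1}\Delta\mathcal W$. The pairing $\int u\Delta y$ identifies each of $\mathcal U_1$ and $\mathcal W$ with the dual of the other.

Write $u=u_0+u_1$ accordingly, and test the first component of $A(0)(u,w)$ separately on $\mathcal U_0$ and on $\mathcal U_1$. The resulting system is triangular:

- The second component determines $u_1$ through an isomorphism.
- The first component, tested on $\mathcal U_0$, acts on $u_0$ through the form $\int m\,u_0u_0'$.
- The first component, tested on $\mathcal U_1$, then determines $w$ through an isomorphism.

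By (6), $\sigma$ times the middle form is a compact perturbation of a coercive form on $\mathcal U_0$. This proves the claim.

*Step 2: $A(-\tau^2)$ is injective for large $\tau>0$.* Let $A(-\tau^2)(u,w)=0$. We may take $u$ and $w$ real. Put $v=u+\tau^2w\in\mathcal U$. In $D$ we have

$$(\Delta-\tau^2n)u=0,\qquad(\Delta-\tau^2)v=0,\qquad(\Delta-\tau^2)w=-mu,\qquad(\Delta-\tau^2n)w=-mv.$$

Testing the second component with $y=w$ gives $\int muv=0$. Therefore

$$\int mu^2=-\tau^2\int muw=-\tau^2\int\big(|\nabla w|^2+\tau^2w^2\big)\le0,$$

$$\int mv^2=\tau^2\int mvw=\tau^2\int\big(|\nabla w|^2+\tau^2nw^2\big)\ge0.$$

Choose $\chi\in C_0^\infty(D)$ equal to $1$ on $K$. If $(\Delta-\tau^2\tilde n)\varphi=0$ with $\tilde n=n$ or $\tilde n=1$, then

$$\int|\nabla(\chi\varphi)|^2+\tau^2\int\tilde n\chi^2\varphi^2=\int|\nabla\chi|^2\varphi^2.$$

Hence $\|\varphi\|_{L^2(K)}\le C\tau^{-1}\|\varphi\|_{\mathcal U}$ for $\varphi=u$ and for $\varphi=v$. For large $\tau$, (6) then gives $\sigma\int m\varphi^2\ge\frac c2\|\varphi\|^2_{\mathcal U}$.

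If $\sigma=1$ we obtain $u=0$, and if $\sigma=-1$ we obtain $v=0$. In both cases the two identities above give $w=0$, and so $u=v=0$.

By the analytic Fredholm theorem, $A(\lambda)^{-1}$ is meromorphic in $\mathbb C$. The lemma follows by considering its Laurent series at $0$. $\square$

**Theorem 2.** *Let $p(k)$ be a polynomial in $k$ with coefficients in $\mathcal H$, such that $p(0)\ne0$. If $b_k(p(k),h)=O(k^N)$ for every $h\in\mathcal H$, where $N$ is an integer, then $N\le\nu$.*

*Proof.* Put $u(k)=(I-k^2G(k)m)^{-1}V_kp(k)$. This function is holomorphic in $k$, satisfies $u(0)=p(0)$, and solves $(\Delta+k^2n)u=0$ in $B$. The function $mu(k)=T(k)V_kp(k)$ is holomorphic with values in $\mathcal U'$.

We construct $w_0,\dots,w_{N-1}\in\mathcal W$ such that, for $0\le j\le N$,

$$
mu(k)+(\Delta+k^2)\sum_{i<j}k^iw_i=k^jg_j(k), \tag{7}
$$

with $g_j$ holomorphic and $\mathcal U'$-valued. For $j=0$ there is nothing to prove.

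Suppose that (7) holds for some $j<N$, and pair it with $V_kh$. The terms containing $w_i$ vanish, since $w_i\in H_0^2(D)$ and $V_kh$ solves the Helmholtz equation. Thus $k^j(g_j(k),V_kh)=O(k^N)$, and so $g_j(0)$ is orthogonal to $\mathcal H$.

Let $w_j$ be the convolution of $g_j(0)$, extended by zero, with $-\frac1{2\pi}\log|x|$. By the multipole expansion, $w_j$ vanishes for large $|x|$. It is harmonic in the connected set $\mathbb R^2\setminus\overline D$, so it vanishes there. As $w_j\in H^2(\mathbb R^2)$ and $D$ is Lipschitz, $w_j\in H^2_0(D)$. Since $\Delta w_j=-g_j(0)$, we have $w_j\in\mathcal W\subset\mathcal U'$. The function $g_j(k)+(\Delta+k^2)w_j$ vanishes at $k=0$, which gives (7) for $j+1$.

With $w(k)=\sum_{i<N}k^iw_i$, the first component of $A(k^2)(u(k),w(k))$ is $O(k^N)$ and the second is zero. Lemma 4 yields $\|u(k)\|_{\mathcal U}=O(k^{N-\nu})$. Since $u(0)\ne0$, we must have $N\le\nu$. $\square$

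## 4. The inverse of $I-sX(k)$

We shall take $s=k^{1-2l}$. In the expansion (3) of $sJ(k)$, the modes of degree less than $l$ then have large coefficients and the others have small ones. The inversion thus reduces to that of $b_k$ on $\mathcal H_l$. Since $b$ may be degenerate, we first construct a suitable basis.

**Lemma 5.** *There are integers $r\ge0$, $l_0\ge1$ and $l_1\ge l_0+\nu$, and polynomials $y_1(k),\dots,y_r(k)\in\mathcal H_{l_0}$ defined for small $k>0$, with the following properties.*

*(a) $y_j(k)=O(k^{-\nu})$, and $b_k(y_j(k),h)=O(1)$ for each $h\in\mathcal H$.*

*(b) For each $l\ge l_1$, the $y_j(k)$ can be completed by polynomials independent of $k$ to a basis $\mathfrak B_l(k)$ of $\mathcal H_l$.*

*(c) The matrix of $b_k$ in this basis, perturbed by any matrix that is $o(1)$, has a bounded inverse as $k\downarrow0$.*

*Proof.* Let $\mathcal N=\{p\in\mathcal H: b(p,\cdot)=0\}$. By Lemma 3 its dimension $r$ is finite. If $r=0$, Steps 1 and 2 below are empty.

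*Step 1: correcting the null directions.* Consider families $\pi_1(k),\dots,\pi_r(k)$ of polynomials in $k$, with coefficients in $\mathcal H$, whose values at $k=0$ form a basis of $\mathcal N$. Let $\nu_i$ be the largest integer such that $b_k(\pi_i(k),h)=O(k^{\nu_i})$ for all $h\in\mathcal H$. Theorem 2 gives $1\le\nu_i\le\nu$. We choose a family for which $\sum\nu_i$ is maximal, and set

$$\lambda_i(h)=\lim_{k\to0}k^{-\nu_i}b_k(\pi_i(k),h).$$

We claim that, for real $c_i$ and $p\in\mathcal H$,

$$
\sum_ic_i\lambda_i=b(p,\cdot)\ \text{ on }\mathcal H\quad\Longrightarrow\quad c_1=\dots=c_r=0. \tag{8}
$$

Otherwise, among the indices with $c_i\neq0$, choose $i_0$ with $\nu_{i_0}$ maximal. Replace $\pi_{i_0}$ by

$$\sum_{c_i\ne0}c_ik^{\nu_{i_0}-\nu_i}\pi_i(k)-k^{\nu_{i_0}}p.$$

The values at $k=0$ still form a basis of $\mathcal N$, while $\nu_{i_0}$ increases. This contradicts maximality.

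*Step 2: diagonalizing.* The matrix with entries $k^{-\nu_i-\nu_j}b_k(\pi_i,\pi_j)$ is symmetric, real for real $k$, and meromorphic at $0$. By Rellich's theorem [7, Chapter II, §6], applied after multiplication by $k^{2\nu}$, it is diagonalized by a real analytic orthogonal matrix $R(k)$. The eigenvalues $\mu_j(k)$ are meromorphic. We number them so that $\mu_1,\dots,\mu_t$ are bounded and $|\mu_j(k)|\to\infty$ for $j>t$.

Choose $l_0$ so that all the $\pi_i(k)$ lie in $\mathcal H_{l_0}$, and put

$$y_j(k)=\sum_iR_{ij}(k)\,k^{-\nu_i}\pi_i(k).$$

Then

$$b_k(y_i,y_j)=\mu_j(k)\delta_{ij},\qquad b_k(y_j,h)\to\Lambda_j(h):=\sum_iR_{ij}(0)\lambda_i(h).$$

This proves (a). Since $R(0)$ is invertible, (8) also holds for the $\Lambda_j$. Moreover $b_k(y_j,\pi_i)=k^{\nu_i}R_{ij}\mu_j$, which tends to $0$ if $j\le t$. Hence

$$
\Lambda_j=0\ \text{ on }\mathcal N\qquad(j\le t). \tag{9}
$$

*Step 3: the limit form.* Let $\mathcal H'$ be the direct sum of a complement of $\mathcal N$ in $\mathcal H_{l_0}$ and the span of the $h_\alpha$ with $|\alpha|\ge l_0$. Put $\mathcal H_l'=\mathcal H'\cap\mathcal H_l$. For $l\ge l_0$ and small $k$, the $y_j(k)$ together with a fixed basis of $\mathcal H_l'$ form a basis of $\mathcal H_l$. This is (b).

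On $\mathbb R^t\oplus\mathcal H'$ consider the symmetric form

$$\beta\big((c,p),(c',p')\big)=\sum_{j\le t}\Big(\mu_j(0)c_jc_j'+c_j\Lambda_j(p')+c_j'\Lambda_j(p)\Big)+b(p,p').$$

Suppose that $(c,p)$ is $\beta$-orthogonal to the whole space. Then $\sum c_j\Lambda_j+b(p,\cdot)$ vanishes on $\mathcal H'$, and by (9) it vanishes on $\mathcal N$. So it is zero on $\mathcal H$. By (8), $c=0$, and then $p\in\mathcal N\cap\mathcal H'=\{0\}$. Thus $\beta$ is nondegenerate.

By Lemma 3, the subspaces on which $\sigma\beta$ is negative definite have bounded dimension. Lemma 7 in the Appendix now gives $l_1\ge l_0+\nu$ such that the matrix $\beta_l$ of $\beta$ on $\mathbb R^t\oplus\mathcal H_l'$ is invertible for all $l\ge l_1$.

Listing the $y_j$ with $j>t$ first, the perturbed matrix in (c) has the form

$$\begin{pmatrix}\operatorname{diag}(\mu_j)_{j>t}+o(1)&O(1)\\ O(1)&\beta_l+o(1)\end{pmatrix}.$$

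The inverse of the first diagonal block tends to zero, so its Schur complement tends to $\beta_l$. This proves (c). $\square$

Let $\mathcal Y(k)$ be the complex span of $y_1(k),\dots,y_r(k)$. This space does not depend on $l$, which will be essential in Section 5.

**Theorem 3.** *Let $l\ge l_1$ and $s=k^{1-2l}$. For small $k>0$ the operator $I-sX(k)$ is invertible, and in $L^2(B)$*

$$k^{-l}\big(I-sX(k)\big)^{-1}u^i=V_k\big(Z_l+q_l(k)\big)+V_k\eta_l(k)+O(k),$$

*where $q_l(k)$ is bounded in $\mathcal H_l^{\mathbb C}$ and $\eta_l(k)\in\mathcal Y(k)$.*

*Proof.* Constants may depend on $l$.

*Step 1: splitting the modes.* Define $\Gamma:\ell^2\to L^2(B)$ and its transpose by

$$\Gamma\xi=\sum_{|\alpha|\ge l}\kappa_{|\alpha|}k^{|\alpha|-l}\xi_\alpha e_\alpha,\qquad\Gamma^t\varphi=\Big(\kappa_{|\alpha|}k^{|\alpha|-l}(\varphi,e_\alpha)\Big)_{|\alpha|\ge l}.$$

Both are bounded uniformly for $0<k\le1$. By (3) and (4),

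$$sJ\varphi=\sum_{|\alpha|<l}\kappa_{|\alpha|}^2k^{1-2l+2|\alpha|}(\varphi,e_\alpha)e_\alpha+k\Gamma\Gamma^t\varphi,\qquad u^i=V_kp^i+k^l\tilde u,$$

where

$$p^i=\sum_{j<l}k^jZ_j,\qquad\tilde u=\sum_{j\ge l}k^{j-l}V_kZ_j=V_kZ_l+O(k).$$

Let $Q_k$ be the bilinear form on $\mathcal H_l^{\mathbb C}$ that is diagonal in the basis $(h_\alpha)$, with entries $\kappa_{|\alpha|}^{-2}k^{2l-1-2|\alpha|}$. Then $v=u^i+sXv$ holds if and only if $v=V_kp+k^l\tilde u+\Gamma\xi$, where $p\in\mathcal H_l^{\mathbb C}$ and $\xi\in\ell^2$ satisfy

$$
\xi=k\Gamma^tTv,\qquad Q_k(p-p^i,h)=(Tv,V_kh)\quad\text{for all }h\in\mathcal H_l. \tag{10}
$$

For small $k$, the operator $S=(I-k\Gamma^tT\Gamma)^{-1}$ exists and is uniformly bounded. The first equation in (10) gives

$$
\xi=kS\,\Gamma^tT\big(V_kp+k^l\tilde u\big). \tag{11}
$$

Write $Mh=\Gamma^tTV_kh$. Substituting (11) into the second equation and using the symmetry of $T$, we obtain

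$$
b_k(p,h)+k(SMp,Mh)-Q_k(p,h)=-Q_k(p^i,h)-k^l(\tilde u,TV_kh)-k^{l+1}(S\Gamma^tT\tilde u,Mh). \tag{12}
$$

*Step 2: estimates in the basis $\mathfrak B_l(k)$.* Let $y$ and $y'$ be elements of this basis. By Lemma 5(a), $b_k(y,h_\alpha)=O(1)$ for each $\alpha$. We also have $|b_k(y,h_\alpha)|\le C^{|\alpha|+1}k^{-\nu}$ uniformly in $\alpha$. Using the first bound for $|\alpha|<l+\nu$ and the second for the remaining $\alpha$, we get

$$\sum_{|\alpha|\ge l}\kappa_{|\alpha|}k^{|\alpha|-l}\,|b_k(y,h_\alpha)|=O(1).$$

Therefore

$$
My=O(1)\ \text{ in }\ell^2,\qquad(\tilde u,TV_ky)=O(1). \tag{13}
$$

Next we claim that

$$
Q_k(y,y')=O(k),\qquad Q_k(p^i,y)=O(k^l). \tag{14}
$$

For the basis elements that do not depend on $k$, this follows from $|\alpha|\le l-1$. The $y_j(k)$ have degree at most $l_0-1$ and size $O(k^{-\nu})$. If one of them occurs, the two expressions are $O(k^{2l+1-2l_0-2\nu})$ and $O(k^{2l-l_0-\nu})$ respectively. Since $l\ge l_0+\nu$, (14) follows.

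*Step 3: solving.* By (13) and (14), the matrix of the left side of (12) in the basis $\mathfrak B_l(k)$ differs from that of $b_k$ by $O(k)$. The right side is $O(k^l)$ on each basis element. By Lemma 5(c), equation (12) has a unique solution $p$, and its coordinates in $\mathfrak B_l(k)$ are $O(k^l)$.

The same computation with $u^i$ replaced by $0$ shows that $I-sX$ is injective. It is invertible because $X$ is compact.

Finally, (11) and (13) give $\xi=O(k^{l+1})$. Write $k^{-l}p=q_l(k)+\eta_l(k)$, with $\eta_l(k)\in\mathcal Y(k)$ and $q_l(k)$ in the span of the remaining basis elements. Then $q_l(k)$ is bounded, and $k^{-l}v$ has the stated form. $\square$

## 5. Main result on uniqueness

We now return to the two media of Theorem 1. The term $V_k\eta_l(k)$ in Theorem 3 may be unbounded. However, for all $l$ it lies in the same space of dimension $r$, so it can be removed by imposing $r$ linear conditions.

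**Theorem 4.** *Under the hypotheses of Theorem 1, the matrix*

$$\Big(\int f\,z^j\bar z^{\,j'}dx\Big)_{j,j'\ge0}$$

*has rank at most $l_1+r$.*

*Proof.* Fix $L\ge l_1+r$ and put $d=L+1-l_1-r$. For $l_1\le l\le L$, let

$$v_l(k)=k^{-l}\big(I-k^{1-2l}X_1(k)\big)^{-1}u^i\in\mathcal K(k).$$

Since $\dim\mathcal Y(k)=r$, there are $d$ orthonormal vectors $c(k)=(c_l(k))_{l_1\le l\le L}$ satisfying $\sum_lc_l(k)\eta_l(k)=0$.

We pass to a sequence $k\downarrow0$ along which these vectors and all the $q_l(k)$ converge. The limit vectors $c$ are again orthonormal. Put $p_l=Z_l+\lim q_l(k)$. For each of the $d$ vectors, Theorem 3 gives

$$\sum_lc_l(k)v_l(k)\longrightarrow\sum_lc_lp_l\qquad\text{in }L^2(B).$$

By Lemma 2, $\sum_lc_lp_l\in\mathcal P$.

Every $p\in\mathcal H^{\mathbb C}$ is uniquely of the form $p^++p^-$, where $p^+$ is a polynomial in $z$ and $p^-$ is a polynomial in $\bar z$ without constant term. The product $p^-\bar z^{\,j'}$ is harmonic and $1\in\mathcal P$, so $\int fp^-\bar z^{\,j'}dx=0$. Hence every $p\in\mathcal P$ satisfies

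$$
\int f\,p^+\,\bar z^{\,j'}dx=0\qquad\text{for all }j'\ge0. \tag{15}
$$

By (4), $p_l^+$ has degree exactly $l$, so these polynomials are linearly independent. The $d$ vectors $c$ therefore yield $d$ linearly independent polynomials $\sum_lc_lp_l^+$, of degree at most $L$, that satisfy (15). Thus the rows of the matrix with $j\le L$ span a space of dimension at most $L+1-d=l_1+r$. This bound does not depend on $L$. $\square$

**Proof of Theorem 1.** By Theorem 4 and Luecking's theorem (Theorem 5 in the Appendix), the measure $f\,dx$ is supported on a finite set. Since it is absolutely continuous, $f=n_1-n_2$ vanishes almost everywhere. $\square$

### 5.1. Discussion

Any index of refraction satisfies Assumption 1 after it has been surrounded by a ring of nonzero constant contrast, however thin and weak. One plane wave then determines both the medium and the ring.

The degeneracy treated in Lemma 5 does occur, with arbitrarily large $r$. Take a radial contrast that is a positive constant in an outer ring, and choose it inside so that $\int m|x|^{2l}dx=0$ for all $l<L$. After multiplication by a small constant, which keeps $n$ positive, Assumption 1 holds and $\mathcal N\supset\mathcal H_L$.

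Theorem 1 does not settle the problem for every pair of indices. If both contrasts change sign along the outer boundary, or take opposite signs on different components, Lemma 3 is not available and we make no claim. The argument is also specific to the plane, since Lemma 1 uses the logarithm in the fundamental solution and (15) uses the splitting of harmonic polynomials.

## 6. Appendix

**Lemma 6.** *Under Assumption 1, $\mathcal W$ is compactly embedded in $\mathcal U'$.*

*Proof.* The space $\mathcal W$ embeds continuously in $H_0^2(D)$. So if $a=1$, the result is Rellich's compactness theorem.

In the second case, write $a=e^{-g(\rho)}$ with $g(t)=-\gamma\log t$ or $g(t)=t^{-\gamma}$. The function $g$ is decreasing. On bounded intervals it satisfies $g''\ge ct^{-2}$ and $|g'|\le tg''$. For $0<\varepsilon<1$ put $\psi=g(\rho+\varepsilon)+C_0|x|^2$, so that

$$\Delta\psi=g''|\nabla\rho|^2+g'\Delta\rho+4C_0.$$

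Where $\rho+\varepsilon$ is small, $|\nabla\rho|$ is bounded below and the first term dominates the second. Elsewhere both terms are bounded. For $C_0$ large we therefore have $\Delta\psi\ge c(\rho+\varepsilon)^{-2}$, uniformly in $\varepsilon$.

For $\varphi\in H_0^1(D)$, integration by parts gives the identity underlying Hörmander's $L^2$ estimates [6]:

$$\int|\partial\varphi|^2e^\psi=\int|\bar\partial\varphi+\varphi\,\bar\partial\psi|^2e^\psi+\frac14\int(\Delta\psi)|\varphi|^2e^\psi.$$

The same identity holds with $\partial$ and $\bar\partial$ interchanged. Apply the first to $w\in\mathcal W$ and the second to $\partial w$. This gives

$$\int(\rho+\varepsilon)^{-2}|w|^2e^\psi\le C\int|\partial w|^2e^\psi\le C\int|\Delta w|^2e^\psi\le C\|w\|^2_{\mathcal W}.$$

Letting $\varepsilon\to0$, we obtain $\int\rho^{-2}|w|^2a^{-1}dx\le C\|w\|_{\mathcal W}^2$. So the part of $\|w\|_{\mathcal U'}$ coming from $\{\rho<\delta\}$ is at most $C\delta\|w\|_{\mathcal W}$. On $\{\rho\ge\delta\}$ the weight $a^{-1}$ is bounded, and Rellich's theorem applies. $\square$

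**Lemma 7.** *Let $\beta$ be a nondegenerate symmetric form on a real vector space $E$ that is the union of an increasing sequence of subspaces $E_l$. If the subspaces on which $\beta$ is negative definite have bounded dimension, then $\beta$ is nondegenerate on $E_l$ for all large $l$.*

*Proof.* Let $E_-$ be a negative definite subspace of maximal dimension, and let $E_+$ be its $\beta$-orthogonal complement. Then $E=E_-\oplus E_+$, and $\beta\ge0$ on $E_+$ by maximality. By the Cauchy–Schwarz inequality, a vector $x\in E_+$ with $\beta(x,x)=0$ is orthogonal to $E_+$, and hence to $E$. So $\beta$ is positive definite on $E_+$. For large $l$ we have $E_-\subset E_l$, and then $E_l=E_-\oplus(E_l\cap E_+)$. $\square$

Finally, we state the result used in Section 5.

**Theorem 5** (Luecking [13]). *Let $\mu$ be a complex Borel measure with compact support in $\mathbb C$. If the matrix $\big(\int z^j\bar z^{\,j'}d\mu\big)_{j,j'\ge0}$ has finite rank, then $\mu$ is a finite linear combination of point masses.*
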